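\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\df}{def}

\title{Almost representations and cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
By a theorem of Kazhdan, an almost representation of a surface group need not be close to a representation in the operator norm. We prove that for cubulated hyperbolic groups, and for cocompact lattices in $SO(m,1)$, every obstruction disappears after tensoring with one fixed representation, which can be chosen to have an almost invariant vector. The resulting distance to a representation is linear in the defect, uniformly over all coefficient C*-algebras.

We also prove that a finitely presented group is hyperbolic if and only if its almost representations extend, with linear loss, to uniform almost representations. As an application we approximate almost representations of the first class of groups by completely positive maps at a polynomial rate.
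\end{abstract}

\tableofcontents

\section{Introduction}

Asymptotic homomorphisms are much easier to find than $\ast$-homomorphisms, and one would like to know how much of the difference can be repaired. Shulman \cite{Sh} showed that every asymptotic homomorphism is equivalent to a contractive positive one, and that $\ast$-homomorphisms from separable cones lift to such maps. The completely positive version of her lifting theorem assumes that a completely positive lift is given. Complete positivity is a real restriction, and it is what separates the definition of a quasidiagonal trace from that of an MF-trace.

For group C*-algebras these are questions of stability. Let $\Gamma=\langle S\mid R\rangle$ be a finitely presented group and $B$ a unital C*-algebra. The {\it defect} of a map $u:S\to U(B)$ is
$$\df(u)=\max_{r\in R}\|u(r)-1\|.$$
If $\Gamma$ is virtually free, a map of small defect is close to a representation \cite{ESS}. This fails for $\mathbb Z^2$ \cite{Voi} and for hyperbolic surface groups \cite{Kaz}, and even-degree cohomology is an obstruction in great generality \cite{Dad}. One therefore enlarges the Hilbert space. When $C^*(\Gamma)$ has the Lifting Property, $u$ is close to a corner of a representation. Fournier-Facio and Willett \cite{FW} established this property for $3$-manifold groups, limit groups and virtually free-by-cyclic groups, among others. It fails for many Kazhdan groups \cite{ISW} and for $F_2\times F_2$ \cite{Io, Ro}. The Lifting Property gives no rate of approximation, and it does not specify the complementary corner.

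Here we prescribe the enlargement in advance. We tensor $u$ with a representation that depends neither on $u$ nor on $B$, and we ask for an estimate that is linear in $\df(u)$. The first part of the paper determines the groups for which this is possible.

\medskip

{\bf Theorem.} {\it (Theorem \ref{characterization}) For a finitely presented group $\Gamma$ the following are equivalent, with constants $C$ independent of $B$ and $u$:
\begin{enumerate}
\item $\Gamma$ is hyperbolic;
\item every $u$ is, on $S$, within $C\df(u)$ of a map $V:\Gamma\to U(B)$ with $\|V(g)V(h)-V(gh)\|\le C\df(u)$ for all $g,h\in\Gamma$;
\item every $u\otimes\lambda$ is within $C\df(u)$ of a representation, where $\lambda$ is the regular representation;
\item condition 3 holds with some unitary representation in place of $\lambda$.
\end{enumerate}}

\noindent This is a non-abelian form of Mineyev's characterization of hyperbolicity by bounded cohomology \cite{Min1, Min2}. For negatively curved manifolds, uniform almost representations arise as holonomies along geodesics; see \cite{Kaz, BV}, and \cite{BOT} for the general theory. We carry that idea out on an arbitrary hyperbolic group.

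Tensoring with $\lambda$ forgets too much: for instance, it makes all representations on a given space equivalent. The main result of the paper is that for a large class of groups one can use a representation arbitrarily close to the trivial one, so that $u$ survives as a corner.

\medskip

{\bf Theorem.} {\it (Theorem \ref{main}) Let $\Gamma$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex, or a cocompact lattice in $SO(m,1)$. There are constants $C$ and $n$ with the following property. For every $\eta\in(0,1)$ there is a unitary representation $\rho$ of $\Gamma$ on a separable Hilbert space $H$ such that
\begin{enumerate}
\item $|\langle\rho(s)\xi,\xi\rangle-1|\le\eta$ for some unit vector $\xi$ and all $s\in S$;
\item for every $B$ and every $u:S\to U(B)$ there is a homomorphism $\pi:\Gamma\to U(M(B\otimes K(H)))$ with
$$\|\pi(s)-u(s)\otimes\rho(s)\|\le C\eta^{-2n}\df(u),\qquad s\in S.$$
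\end{enumerate}}

\noindent In the first case $n$ is the dimension of the complex. The theorem applies to finitely presented $C'(1/6)$ groups \cite{Wise} and to fundamental groups of closed real hyperbolic manifolds of every dimension. There is no assumption on cohomology. Its conclusion does not follow from the Lifting Property: by the first theorem it fails for $\mathbb Z^2$.

The proof is a Newton iteration, as in \cite{Kaz, DGLT}. There each step requires a cohomology class to vanish. In our setting the class need not vanish, and each step uses a new tensor factor instead. We take the representation associated with the kernel $q^{d(x,y)}$ on the complex, written in an orthonormal basis indexed by the vertices, as in \cite{PS} for trees and \cite{GH} for cube complexes. The first theorem yields an exact representation by unbounded, essentially triangular matrices. Hyperbolicity allows us to conjugate it so that it becomes unitary up to a quadratic error.

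The last section contains applications.

\medskip

{\bf Corollary.} {\it (Corollaries \ref{ucp} and \ref{traces}) For $\Gamma$ as in the main theorem, every $u:S\to U(B)$ is within $C\df(u)^{1/(2n+1)}$ of a unital completely positive map $C^*(\Gamma)\to B$. In particular, all MF-traces on $C^*(\Gamma)$ are quasidiagonal.}

\medskip

Our results concern defects in the operator norm. They do not decide which amenable traces are quasidiagonal; Ozawa \cite{Oz} has shown that not all are. Nor do they answer the question in \cite{FW} of whether an infinite Kazhdan group can have the Lifting Property.

\section{Preliminaries}

{\bf Almost representations.}

\medskip

Write $\Gamma=F/N$, where $F$ is free on $S$. A map $u:S\to U(B)$ extends to a homomorphism on $F$. We put
$$B_u=C^*(u(N)).$$
This is a unital subalgebra of $B$ normalized by $u(F)$. For each $g\in\Gamma$ we fix a lift $\bar g\in F$, with $\bar 1=1$. We use the same letter for an element of $S$ and its image in $\Gamma$. Tensor products are minimal.

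The notation $O(t)$ stands for a quantity of norm at most $Ct$. All constants may depend on the presentation and on the geometric data, but never on $B$, $u$, or the parameters $q$ and $\eta$ below. For example, $u(w)=1+O(\df(u))$ when $w$ ranges over a fixed finite subset of $N$.

\bigskip

{\bf Hyperbolic groups.}

\medskip

Let $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$. Every non-elementary hyperbolic group has a left-invariant, roughly geodesic metric, quasi-isometric to a word metric, such that
\begin{equation}\label{strong}
e^{-(x|y)_z}\le e^{-(x|y')_z}+e^{-(y'|y)_z}
\end{equation}
for all $x,y,y',z$. A multiple of the Green metric has these properties \cite{NS}. Inequality (\ref{strong}) implies $(x|y)_z\ge\min\{(x|y')_z,(y'|y)_z\}-\log2$.

We also use the following criterion \cite[Th. 7]{Min2}. A finitely presented group is hyperbolic if there is $C$ such that every real $1$-cycle $z$ in its Cayley $2$-complex bounds a real $2$-chain of $\ell^1$-norm at most $C\|z\|_1$.

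\bigskip

{\bf Cube complexes.}

\medskip

Let $X$ be the vertex set of a CAT(0) cube complex of dimension at most $n$. We use the following standard facts; see \cite{Sag, Roller}. The edge-path distance $d(x,y)$ is the number of hyperplanes separating $x$ from $y$. The interval $[x,y]$ consists of the vertices $z$ such that every hyperplane separating $x$ from $z$ also separates $x$ from $y$. It has at most $2^{d(x,y)}$ elements. Any three vertices have a median, which lies on the majority side of every hyperplane.

Let $D_x(z)$ be the set of hyperplanes that are dual to an edge at $z$ and separate $z$ from $x$. The corresponding edges span a cube. Hence these hyperplanes cross pairwise and $|D_x(z)|\le n$. For $E\subset D_x(z)$, let $z_E$ be the vertex of this cube obtained from $z$ by crossing the hyperplanes in $E$. Finally:

\medskip

\noindent ($\ast$) If a hyperplane $U$ separates $z$ from $x$, then there is $W\in D_x(z)$ such that the side of $W$ containing $z$ lies in the side of $U$ containing $z$.

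\medskip

\noindent Consequently $z\in[x,y]$ if and only if every $W\in D_x(z)$ separates $x$ from $y$.

\section{Uniform almost representations}

We first construct a substitute for geodesics whose triangles have bounded area. For $Z\subset\Gamma$ let $\Sigma(Z)$ be the unit sphere of the real Hilbert space $\ell^2(Z)$. By the {\it area} of a piecewise smooth map $\Phi$ from a rectangle to $\Sigma(Z)$ we mean $\iint\|\partial_1\Phi\|\,\|\partial_2\Phi\|$. Triangles are regarded as degenerate rectangles.

\begin{lemma}\label{paths}
Let $\Gamma$ be non-elementary hyperbolic. There are constants $C,R_0$ and piecewise smooth paths $c_{xy}$ from $\delta_x$ to $\delta_y$ in $\Sigma(\Gamma)$, for $x,y\in\Gamma$, such that

(i) $c_{gx,gy}=gc_{xy}$, and $c_{yx}$ is the reverse of $c_{xy}$;

(ii) each loop $c_{xy}c_{yy'}c_{y'x}$ bounds a disc made of finitely many rectangles of total area at most $C$, each lying in some $\Sigma(Z)$ with ${\rm diam}\,Z\le R_0$.
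\end{lemma}

\begin{proof}
We use the metric in (\ref{strong}). For $0\le t\le d(x,y)$ put
$$w^{xy}_t(z)=\big(L-(x|y)_z\big)_+\,\big(L-|t-(y|z)_x|\big)_+ .$$
Since the metric is roughly geodesic, we can fix $L$ so that each of these functions takes a value at least $1$. Let $v^{xy}_t=w^{xy}_t/\|w^{xy}_t\|_2$. A {\it segment} between two non-negative unit vectors will mean their linear interpolation, normalized.

The path $c_{xy}$ consists of the segment from $\delta_x$ to $v_0^{xy}$, the path $v_t^{xy}$, and the segment from its endpoint to $\delta_y$. Since $(y|z)_x+(x|z)_y=d(x,y)$, (i) holds.

Fix $x,y,y'$ and let $m=(y|y')_x$. We have $(y|z)_x=d(x,z)-(x|y)_z$, so on the support of $w_t^{xy}$
\begin{equation}\label{support}
(y|z)_x\ge t-L,\qquad d(x,z)\le t+2L.
\end{equation}
Let $I\subset[0,m]$ be an interval of length at most $1$ with left endpoint $t_0$. Suppose that each of $z,z'$ lies in the support of $w^{xy}_t$ or $w_t^{xy'}$ for some $t\in I$. Hyperbolicity and (\ref{support}) give $(z|z')_x\ge t_0-L-2\log2$, and hence $d(z,z')\le6L+2+4\log2$. So all these supports lie in one set of bounded diameter and bounded cardinality. In particular, $t\mapsto v_t^{xy}$ has bounded speed.

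For fixed $t$ and $d(x,z)$, the number $w_t^{xy}(z)$ is a $2L$-Lipschitz function of $a=(x|y)_z$ that vanishes for $a\ge L$. It is therefore a $2Le^L$-Lipschitz function of $e^{-a}$. By (\ref{strong}) and (\ref{support}), for $t\le m$ and $z$ in either support,
$$|w^{xy}_t(z)-w_t^{xy'}(z)|\le2Le^Le^{-(y|y')_z}\le2Le^Le^{d(x,z)-m}=O(e^{t-m}).$$
Thus $\|v_t^{xy}-v_t^{xy'}\|=O(e^{t-m})$. The segments from $v_t^{xy}$ to $v_t^{xy'}$, $0\le t\le m$, therefore sweep out a strip of bounded area. We cut it into rectangles along intervals $I$ as above.

Do the same at $y$ and at $y'$. Since $(y|y')_x+(x|y')_y=d(x,y)$, the inner ends of the three strips form a triangle of segments. There is also one triangle of segments at each of $\delta_x,\delta_y,\delta_{y'}$. Each of these four triangles is supported on a set of bounded diameter, and we fill it with normalized convex combinations of its vertices.
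\end{proof}

The connection used next comes from the usual almost idempotent attached to an almost representation, as in \cite{CGM}.

\begin{proposition}\label{uniform}
Let $\Gamma$ be hyperbolic and let $u:S\to U(B)$ have sufficiently small defect $\epsilon$. There is $V:\Gamma\to U(B)$ such that, uniformly in $g,h\in\Gamma$ and $s\in S$,
$$V(g)V(h)=V(gh)+O(\epsilon),\qquad V(s)=u(s)+O(\epsilon).$$
Moreover $V(g^{-1})=V(g)^*$ and $V(g)\in B_u\,u(\bar g)$.
\end{proposition}

\begin{proof}
We may assume that $\Gamma$ is non-elementary, by passing to $\Gamma\ast F_2$ and letting $u=1$ on the new generators. Enlarge $R_0$ so that each $c_{1,s}$, $s\in S$, is supported on a set of diameter at most $R_0$. Put
$$u(z,z')=\tfrac12\big(u(\overline{z^{-1}z'})+u(\overline{z'^{-1}z})^*\big).$$
For ${\rm diam}\,Z\le R_0$ and $v\in\Sigma(Z)$, consider the self-adjoint matrix
$$P(v)=\big(v_zv_{z'}u(z,z')\big)_{z,z'\in Z}.$$
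Fix $b\in Z$ and conjugate by the diagonal unitary with entries $u(\overline{b^{-1}z})$. This replaces each $u(z,z')$ by $1+O(\epsilon)$. So after conjugation $P$ is within $O(\epsilon)$, in the $C^1$-norm on $\Sigma(Z)$, of the scalar projection $p^0(v)=vv^T$.

Let $p(v)$ be the spectral projection of $P(v)$ for the part of the spectrum near $1$. By the Riesz formula, the conjugate of $p$ is also within $O(\epsilon)$ of $p^0$ in the $C^1$-norm. The matrix $p(v)$ is supported on the support of $v$, so it does not depend on $Z$. Also $p(\delta_z)=e_{zz}$.

Along a path $c$, write $p_t=p(c(t))$ and define parallel transport by
$$U_t'=U_t[p_t,p_t'],\qquad U_0=p_0.$$
The final value $U(c)$ is a partial isometry from the final projection to the initial one. It is multiplicative under concatenation, and reversing $c$ gives $U(c)^*$.

The curvature of this connection is $p[\partial_1p,\partial_2p]p$. It vanishes for $p^0$, because $p^0(\partial_1p^0)(\partial_2p^0)p^0=\langle\partial_1v,\partial_2v\rangle p^0$ is symmetric in the two indices. Hence for $p$ it is $O(\epsilon\|\partial_1v\|\|\partial_2v\|)$. For a unitary connection, the holonomy around a rectangle differs from the identity by at most the integral of the norm of the curvature. The holonomy around a disc is a product of conjugates of the holonomies around its pieces. By Lemma \ref{paths},
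\begin{equation}\label{triangle}
U(c_{xy})U(c_{yy'})U(c_{y'x})=e_{xx}+O(\epsilon).
\end{equation}

The matrix $U(c_{xy})$ has a single non-zero entry, in position $(x,y)$, and this entry is unitary. By equivariance it has the form $V(x^{-1}y)$. Then $V(g^{-1})=V(g)^*$, and (\ref{triangle}) is the first estimate.

The transport of $p^0$ along $c_{1,s}$ is $e_{1,s}$. Comparing with it, for $b=1$, gives $V(s)=u(\bar s)+O(\epsilon)=u(s)+O(\epsilon)$. Finally, after conjugation by the diagonal unitary with entries $u(\bar z)$, all $P(v)$ have entries in $B_u$. So do all $p(v)$ and $U(c)$. Hence $V(g)u(\bar g)^*\in B_u$.
\end{proof}

\begin{theorem}\label{characterization}
For a finitely presented group $\Gamma$ the following are equivalent. In conditions 2--4, $u$ ranges over all maps from $S$ to the unitary group of any unital C*-algebra $B$.
\begin{enumerate}
\item $\Gamma$ is hyperbolic.
\item There is $C$ such that for every $u$ there is $V:\Gamma\to U(B)$ with
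$$\max_{s\in S}\|V(s)-u(s)\|\le C\df(u),\qquad\sup_{g,h\in\Gamma}\|V(g)V(h)-V(gh)\|\le C\df(u).$$
\item There is $C$ such that for every $u$ there is a homomorphism $\pi:\Gamma\to U(M(B\otimes K(\ell^2\Gamma)))$ with $\max_{s\in S}\|\pi(s)-u(s)\otimes\lambda(s)\|\le C\df(u)$.
\item Condition 3 holds with $\lambda$ replaced by some unitary representation on a non-zero Hilbert space.
\end{enumerate}
\end{theorem}

\begin{proof}
$1\Rightarrow2$. For small defect this is Proposition \ref{uniform}. Otherwise take $V=1$ and enlarge $C$.

$2\Rightarrow3$. We use Fell's absorption argument. Let $W=\sum_xV(x)\otimes e_{xx}$ and $\pi(g)=W(1\otimes\lambda(g))W^*$. Then $\pi(g)=\sum_xV(gx)V(x)^*\otimes e_{gx,x}$ is within $C\df(u)$ of $V(g)\otimes\lambda(g)$.

$3\Rightarrow4$ is clear.

$4\Rightarrow1$. Evaluating on a word $w\in N$ of length $|w|$ gives
\begin{equation}\label{words}
\|u(w)-1\|\le C|w|\df(u).
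\end{equation}
Take the Cayley complex with an edge $(s,x)$ from $x$ to $sx$. Let $a$ be any real $1$-cochain with $\|da\|_\infty\le1$. On $\ell^2\Gamma$ put $u_t(s)\delta_x=e^{ita(s,x)}\delta_{sx}$, for $t>0$. For $w\in N$ the operator $u_t(w)$ is diagonal, with entries $e^{ita(z)}$, where $z$ runs over the loops labelled by $w$. In particular $\df(u_t)\le t$.

Dividing (\ref{words}) by $t$ and letting $t\to0$, we get $|a(z)|\le C\,{\rm length}(z)$ for every loop $z$. A real $1$-cycle is a positive combination of loops without cancellation, so $|a(z)|\le C\|z\|_1$ for every real $1$-cycle. By the Hahn--Banach theorem, the supremum of $|a(z)|$ over such $a$ is the infimum of the $\ell^1$-norms of the fillings of $z$. By the criterion in the Preliminaries, $\Gamma$ is hyperbolic.
\end{proof}

\section{Cubes and stability}

Until Subsection \ref{general}, $\Gamma$ is a torsion-free hyperbolic group acting properly and cocompactly on a CAT(0) cube complex of dimension at most $n$, where $n\ge1$. It acts freely on the vertex set $X$. The valences are bounded by some $\Delta\ge1$, and there is $\delta$ such that
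\begin{equation}\label{fourpoint}
d(x,x')+d(y,y')\le\max\{d(x,y)+d(x',y'),\,d(x,y')+d(x',y)\}+2\delta
\end{equation}
for all vertices. Fix $o\in X$. Write $|z|=d(o,z)$ and $D(z)=D_o(z)$. For a hyperplane $W$, let $W^+$ be its side not containing $o$.

\subsection{Two geometric lemmas}

\begin{lemma}\label{disjoint}
If $(o|z')_z>n\delta$ and $(o|z)_{z'}>n\delta$, then there are $W\in D(z)$ and $W'\in D(z')$ with $W^+\cap W'^+=\emptyset$.
\end{lemma}

\begin{proof}
Let $\mathcal H(x)$ be the set of hyperplanes separating $o$ from $x$. Put $P=\mathcal H(z)\setminus\mathcal H(z')$ and $P'=\mathcal H(z')\setminus\mathcal H(z)$. Then $|P|=(o|z')_z$ and $|P'|=(o|z)_{z'}$. By ($\ast$) and the pigeonhole principle, some $W\in D(z)$ satisfies $W^+\subset U^+$ for more than $\delta$ hyperplanes $U\in P$. Choose $W'\in D(z')$ in the same way.

Suppose that $p\in W^+\cap W'^+$. Then the disjoint sets $Q=P\cap\mathcal H(p)$ and $Q'=P'\cap\mathcal H(p)$ each have more than $\delta$ elements. Consider the medians
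$$y={\rm med}(o,z,z'),\quad x={\rm med}(y,z,p),\quad x'={\rm med}(y,z',p),\quad y'={\rm med}(z,z',p).$$
The sets $\mathcal H(x)$, $\mathcal H(x')$ and $\mathcal H(y')$ are obtained from $\mathcal H(y)=\mathcal H(z)\cap\mathcal H(z')$ by adding $Q$, $Q'$ and $Q\cup Q'$ respectively. So (\ref{fourpoint}) reads
$$2|Q|+2|Q'|\le2\max\{|Q|,|Q'|\}+2\delta,$$
a contradiction.
\end{proof}

A {\it cochain} is a bounded $B$-valued function $A$ on the oriented edges with $A(y,x)=-A(x,y)$. For a bounded $f:X\to B$ let $df(x,y)=f(y)-f(x)$. We need a way of integrating a cochain from $x$ to $y$ in which the two endpoints interact as little as possible.

\begin{lemma}\label{integral}
There are finitely supported real $1$-chains, assigned $\Gamma$-equivariantly to the pairs $(x,y)\in X\times X$, whose pairings $T_A(x,y)$ with cochains $A$ have the following properties.

(i) $T_A(y,x)=-T_A(x,y)$ and $T_{df}(x,y)=f(y)-f(x)$.

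(ii) $\|T_A(x,y)\|\le2^{n+d(x,y)}\|A\|_\infty$.

(iii) Let $J,J'$ be disjoint half-spaces bounded by distinct hyperplanes $W,W'$. Suppose that $x\in J$ has a neighbour $x^-$ across $W$, and that $y\in J'$ has a neighbour $y^-$ across $W'$. Then
$$T_A(x,y)-T_A(x^-,y)-T_A(x,y^-)+T_A(x^-,y^-)=0.$$
\end{lemma}

\begin{proof}
For $z\ne x$ and $D=D_x(z)$, put
$$b_A(x,z)=\frac1{|D|}\sum_{U\in D}\ \sum_{E\subset D\setminus\{U\}}(-1)^{|E|}A(z_{E\cup\{U\}},z_E).$$
Then define
$$I_A(x,y)=\sum_{z\in[x,y]\setminus\{x\}}b_A(x,z),\qquad T_A(x,y)=\tfrac12\big(I_A(x,y)-I_A(y,x)\big).$$
Equivariance, antisymmetry and (ii) are clear.

We have $b_{df}(x,z)=\sum_{E\subset D_x(z)}(-1)^{|E|}f(z_E)$. The substitution $v=z_E$ is a bijection from the pairs $z\in[x,y]$, $E\subset D_x(z)$ to the pairs $v\in[x,y]$, $E\subset D_y(v)$. Therefore
$$f(x)+I_{df}(x,y)=\sum_{v\in[x,y]}f(v)\sum_{E\subset D_y(v)}(-1)^{|E|}=f(y),$$
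since $D_y(v)$ is empty only for $v=y$. This proves (i).

The hypothesis of (iii) is symmetric, so it suffices to prove (iii) for $I_A$. Neither $x$ nor $x^-$ lies in $J'$. Hence
$$I_A(x,y)-I_A(x,y^-)=\sum_{z\in[x,y]\cap J'}b_A(x,z),$$
and likewise for $x^-$. For $z\in J'$, the hyperplanes separating $x^-$ from $z$ are those separating $x$ from $z$, with $W$ removed. So $[x,y]\cap J'=[x^-,y]\cap J'$.

Let $z$ belong to this set. Only $W'$ separates $z$ from ${\rm med}(x,z,y^-)$, and so $W'\in D_x(z)$. Since $W$ does not cross $W'$, we have $W\notin D_x(z)$. Thus $D_{x^-}(z)=D_x(z)$ and $b_A(x^-,z)=b_A(x,z)$. The two sums agree.
\end{proof}

\subsection{Triangular matrices}

Fix $q\in(0,1)$ and put $\kappa=(1-q)^{-n}$. On the vector space with basis $\{\xi_x\}_{x\in X}$, consider the Hermitian form $\langle\xi_x,\xi_y\rangle=q^{d(x,y)}$. Define
\begin{equation}\label{basis}
\zeta_z=(1-q^2)^{-|D(z)|/2}\sum_{E\subset D(z)}(-q)^{|E|}\xi_{z_E}.
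\end{equation}
Crossing a hyperplane changes the distance to $y$ by $\pm1$, so the sum for $\langle\zeta_z,\xi_y\rangle$ factors over $W\in D(z)$. The factor is $1-q^2$ if $y\in W^+$, and it is $0$ otherwise. Hence
\begin{equation}\label{coefficients}
\langle\zeta_z,\xi_y\rangle=\begin{cases}(1-q^2)^{|D(z)|/2}q^{d(z,y)},&z\in[o,y],\\0,&\text{otherwise.}\end{cases}
\end{equation}
By (\ref{basis}) and (\ref{coefficients}), the $\zeta_z$ are orthonormal, and $\{\zeta_z:|z|\le k\}$ has the same span as $\{\xi_z:|z|\le k\}$. So the form is positive definite. Let $H_q$ be the completion, with the unitary representation $\rho_q(g)\xi_x=\xi_{gx}$. All matrices below are written in the basis $\{\zeta_z\}$.

Represent $B$ faithfully and unitally on a Hilbert space $\mathcal K$, and let $\theta=4\Delta$. For an $X\times X$ matrix $T$ over $B(\mathcal K)$, let $\|T\|_+$ be the operator norm of the matrix
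$$\big(\theta^{|z|-|z'|}T(z,z')\big)_{z,z'}.$$
The matrices with $\|T\|_+<\infty$ form a unital Banach algebra $\mathcal T$ under matrix multiplication. They need not be bounded operators. We write $O_+(t)$ for an estimate in the norm $\|\cdot\|_+$.

\begin{lemma}\label{matrices}
(i) If $T$ and its conjugate transpose $T^*$ lie in $\mathcal T$, then $T$ is bounded and $\|T\|\le3\max\{\|T\|_+,\|T^*\|_+\}$. If in addition its entries lie in a unital C*-subalgebra $B_0\subset B$, then $T\in M(B_0\otimes K(H_q))$.

(ii) Suppose that $\|T(z,z')\|\le t\,2^{d(z,z')}$, and that $T(z,z')=0$ unless $(o|z')_z\le n\delta$. Then $T=O_+(t)$.

(iii) The matrix $\rho_q(g)$ has finitely many non-zero entries in each row and column, and $\|\rho_q(g)\|_+\le(2|go|+1)\theta^{|go|}$.
\end{lemma}

\begin{proof}
Let $T_{ij}$ be the finite block with $|z|=i$ and $|z'|=j$.

(i) We have $\|T_{ij}\|\le\theta^{-|i-j|}\max\{\|T\|_+,\|T^*\|_+\}$. So $T$ is the norm-convergent sum of its block diagonals, each of which is a multiplier.

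(ii) On the support of $T$ we have $|z|-|z'|\le2n\delta-d(z,z')$. So the weighted entries have norm at most $t\theta^{2n\delta}(2\Delta)^{-d(z,z')}$. Apply the Schur test.

(iii) Both $\rho_q(g)$ and its adjoint map ${\rm span}\{\xi_x:|x|\le k\}$ into ${\rm span}\{\xi_x:|x|\le k+|go|\}$. So the blocks with $|i-j|>|go|$ vanish. The other blocks are contractions.
\end{proof}

A kernel $T:X\times X\to B$ defines a $B$-valued sesquilinear form on ${\rm span}\{\xi_x\}$ by
$$(\xi_x,\xi_y)\mapsto q^{d(x,y)}T(x,y).$$
Let $\widehat T$ be its matrix in the basis $\{\zeta_z\}$. The conjugate transpose of $\widehat T$ comes from the kernel $T(y,x)^*$. We need two cases.

For a bounded $f:X\to B$, let $M_f$ be the matrix coming from the kernel $f(y)$. It is the matrix of the map $b\otimes\xi_y\mapsto f(y)b\otimes\xi_y$. In particular $M_1=1$.

For a cochain $A$, let $K_A=\widehat{T_A}$. Let $L_A$ be its triangular part: we keep the entries with $|z|<|z'|$, halve those with $|z|=|z'|$, and delete the others.

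\begin{lemma}\label{key}
We have $M_f=O_+(\kappa\|f\|_\infty)$ and $L_A=O_+(\kappa\|A\|_\infty)$. If $f$ and $A$ take skew-adjoint values, then
\begin{equation}\label{splitting}
K_A=L_A+L_A^*,\qquad K_{df}=M_f+M_f^*.
\end{equation}
\end{lemma}

\begin{proof}
The absolute values of the coefficients in (\ref{basis}) sum to at most $2^n\kappa^{1/2}$. So the entries of $M_f$ are $O(\kappa\|f\|_\infty)$. By (\ref{coefficients}), $M_f(z,z')=0$ unless $z\in[o,z']$. Lemma \ref{matrices}(ii) gives the first estimate.

By Lemma \ref{integral}(ii), $K_A(z,z')=O(\kappa2^{d(z,z')}\|A\|_\infty)$. We claim that this entry vanishes when both $(o|z')_z$ and $(o|z)_{z'}$ exceed $n\delta$. Take $W,W'$ from Lemma \ref{disjoint}, and expand the entry using (\ref{basis}). Group the terms in fours, indexed by $E\subset D(z)\setminus\{W\}$ and $E'\subset D(z')\setminus\{W'\}$. Each group involves the vertices
$$x=z_E\in W^+,\qquad x^-=z_{E\cup\{W\}},\qquad y=z'_{E'}\in W'^+,\qquad y^-=z'_{E'\cup\{W'\}}.$$
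Replacing $x$ by $x^-$, or $y$ by $y^-$, multiplies the coefficient by $-q$ and lowers the distance by $1$. So the sum of the group is a scalar multiple of
$$T_A(x,y)-T_A(x^-,y)-T_A(x,y^-)+T_A(x^-,y^-),$$
which is zero by Lemma \ref{integral}(iii). This proves the claim.

If $|z|\le|z'|$, then $(o|z')_z\le(o|z)_{z'}$. So $L_A(z,z')=0$ unless $(o|z')_z\le n\delta$, and Lemma \ref{matrices}(ii) gives the second estimate.

For skew-adjoint values, Lemma \ref{integral}(i) gives $T_A(y,x)^*=T_A(x,y)$ and $T_{df}(x,y)=f(y)+f(x)^*$. This proves (\ref{splitting}).
\end{proof}

\subsection{Squaring the defect}

\begin{proposition}\label{step}
There is $C_0\ge1$ with the following property. Let $u:S\to U(B)$ have defect $\epsilon$, and suppose that $C_0\kappa\epsilon\le1$. Then there are unitaries $v(s)\in M(B_u\otimes K(H_q))\,(u(s)\otimes1)$, $s\in S$, such that
$$\|v(s)-u(s)\otimes\rho_q(s)\|\le C_0\kappa\epsilon,\qquad\df(v)\le C_0\kappa^2\epsilon^2.$$
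\end{proposition}

\begin{proof}
Take $V$ from Proposition \ref{uniform}. Since the action is free, there is an equivariant map $\gamma:X\to\Gamma$. For $g\in\Gamma$, $x\in X$ and an edge $(x,y)$, put
\begin{gather*}
h(x)=V(\gamma(x)),\qquad w_g=V(g)\otimes\rho_q(g),\\
a(x,y)=h(x)V(\gamma(x)^{-1}\gamma(y))h(y)^*,\qquad k_g(x)=h(x)h(g^{-1}x)^*V(g)^*.
\end{gather*}
All $a(x,y)$ and $k_g(x)$ are unitaries in $B_u$, and they equal $1+O(\epsilon)$ uniformly. Also $a(y,x)=a(x,y)^*$. Let
$$A=\tfrac12(a-a^*),\qquad f_g=\tfrac12(k_g-k_g^*).$$
Then $A$ is a cochain, and
$$a=1+A+O(\epsilon^2),\qquad k_g=1+f_g+O(\epsilon^2).$$
In the $O_+$ estimates below, $g$ ranges over $S\cup S^{-1}$. Thus $w_g$ and $w_g^*$ are $O_+(1)$.

\medskip

{\it Claim 1:} There is a homomorphism $\sigma$ from $\Gamma$ to the invertible elements of $\mathcal T$ with
$$\sigma(g)=\big(1+M_{f_g}+L_A-w_gL_Aw_g^*\big)w_g+O_+(\kappa^2\epsilon^2).$$

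{\it Proof of Claim 1:} The matrix $\sigma_0(g)=M_{k_g}w_g$ lies in $\mathcal T$. It represents the map
$$b\otimes\xi_y\mapsto h(gy)h(y)^*b\otimes\xi_{gy},$$
so $\sigma_0$ is a homomorphism. By Lemma \ref{key}, $L_A$ and $M_{f_g}$ are $O_+(\kappa\epsilon)$, and $M_{k_g}=1+M_{f_g}+O_+(\kappa\epsilon^2)$. For $C_0$ large we have $\|L_A\|_+\le1/2$. Take
$$\sigma(g)=(1+L_A)\,\sigma_0(g)\,(1+L_A)^{-1}$$
and expand. Claim 1 is proved.

\medskip

{\it Claim 2:} There are matrices $\alpha_g=O_+(\kappa\epsilon)$ over $B_u$ with $\alpha_g^*=-\alpha_g$ and
$$\alpha_g=M_{f_g}+L_A-w_gL_Aw_g^*+O_+(\kappa\epsilon^2).$$

{\it Proof of Claim 2:} For a function $T$ on edges or on pairs of vertices, write
$$(g\cdot T)(x,y)=V(g)T(g^{-1}x,g^{-1}y)V(g)^*.$$
Since $\gamma(x)^{-1}\gamma(y)$ is $\Gamma$-invariant, we have the exact identity
$$a(x,y)=k_g(x)\,(g\cdot a)(x,y)\,k_g(y)^*.$$
Expanding it shows that the cochain
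$$E_g=A-g\cdot A+df_g$$
is $O(\epsilon^2)$. It has skew-adjoint values in $B_u$. The equivariance in Lemma \ref{integral} gives $T_{g\cdot A}=g\cdot T_A$, and hence $K_{g\cdot A}=w_gK_Aw_g^*$. The entries of this product are finite sums, by Lemma \ref{matrices}(iii). Put
$$\alpha_g=M_{f_g}+L_A-w_gL_Aw_g^*-L_{E_g}.$$
By (\ref{splitting}),
$$\alpha_g+\alpha_g^*=K_{df_g}+K_A-K_{g\cdot A}-K_{E_g}=0.$$
The estimates follow from Lemma \ref{key}. Claim 2 is proved.

\medskip

By Lemma \ref{matrices}(i), $\alpha_s$ is a skew-adjoint element of $M(B_u\otimes K(H_q))$ of operator norm $O(\kappa\epsilon)$. Define
$$v(s)=e^{\alpha_s}w_s.$$
This unitary has the required form, and it is within $O(\kappa\epsilon)$ of $u(s)\otimes\rho_q(s)$.

By the two claims, $v(s)=\sigma(s)+O_+(\kappa^2\epsilon^2)$. The elements $v(s)^{\pm1}$ and $\sigma(s)^{\pm1}$ are $O_+(1)$, so the same estimate holds for the inverses. Since $\sigma$ is a homomorphism, for each $r\in R$ both $v(r)-1$ and its adjoint $v(r^{-1})-1$ are $O_+(\kappa^2\epsilon^2)$. Lemma \ref{matrices}(i) now gives $\|v(r)-1\|=O(\kappa^2\epsilon^2)$.
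\end{proof}

The constant $\kappa$ grows only polynomially as $q\to1$. This lets us iterate with representations that approach the trivial one summably fast. For $\eta\in(0,1)$ put $q_j=1-2^{-j}\eta$, and let
$$(H,\xi)=\bigotimes_{j\ge1}(H_{q_j},\xi_o),\qquad\rho=\bigotimes_{j\ge1}\rho_{q_j}.$$
The representation $\rho$ is well defined because $\sum_j(1-q_j^{|go|})<\infty$. It satisfies
\begin{equation}\label{almostinvariant}
1\ge\langle\rho(g)\xi,\xi\rangle=\prod_jq_j^{|go|}\ge1-|go|\eta.
\end{equation}

\begin{proposition}\label{free}
There is $c>0$ such that, whenever $\epsilon=\df(u)\le c\eta^{2n}$, there is a homomorphism $\pi:\Gamma\to U(M(B\otimes K(H)))$ with
$$\pi(s)=u(s)\otimes\rho(s)+O(\eta^{-n}\epsilon),\qquad\pi(s)\in M(B_u\otimes K(H))\,(u(s)\otimes1)$$
for all $s\in S$.
\end{proposition}

\begin{proof}
Let $\kappa_j=(2^j/\eta)^n$. Choose $c$ so that $\epsilon\le c\eta^{2n}$ implies $C_0\kappa_1^2\epsilon\le4^{-n}$. Put $u_0=u$, and obtain $u_{j+1}$ from $u_j$ by Proposition \ref{step} with $q=q_{j+1}$.

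Let $\epsilon_j=\df(u_j)$. If $\epsilon_j\le4^{-nj}\epsilon$, then $C_0\kappa_{j+1}^2\epsilon_j\le4^{-n}$. So the next step is allowed, and $\epsilon_{j+1}\le4^{-n(j+1)}\epsilon$. Moreover
$$\|u_{j+1}(s)-u_j(s)\otimes\rho_{q_{j+1}}(s)\|\le C_0\kappa_12^{-nj}\epsilon.$$

Write $B_j=M(B_u\otimes K(H_{q_1}\otimes\dots\otimes H_{q_j}))$. If $u_j(s)\in B_j(u(s)\otimes1)$ for all $s$, then $u_j(N)\subset B_j$. Therefore $u_{j+1}(s)\in B_{j+1}(u(s)\otimes1)$, and this holds for all $j$ by induction.

The unitaries $u_j(s)\otimes\bigotimes_{i>j}\rho_{q_i}(s)$ form a Cauchy sequence in norm, and their defects tend to zero. Their limits define $\pi$, and $\|\pi(s)-u(s)\otimes\rho(s)\|\le2C_0\kappa_1\epsilon$.
\end{proof}

\subsection{The main theorem}\label{general}

\begin{theorem}\label{main}
Let $\Gamma=\langle S\mid R\rangle$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex, or a cocompact lattice in $SO(m,1)$, $m\ge2$. There are constants $C$ and $n$ with the following property. For every $\eta\in(0,1)$ there are a unitary representation $\rho$ of $\Gamma$ on a separable Hilbert space $H$ and a unit vector $\xi\in H$ such that
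\begin{enumerate}
\item $|\langle\rho(s)\xi,\xi\rangle-1|\le\eta$ for $s\in S$;
\item for every unital C*-algebra $B$ and every $u:S\to U(B)$ there is a homomorphism $\pi:\Gamma\to U(M(B\otimes K(H)))$ with
$$\|\pi(s)-u(s)\otimes\rho(s)\|\le C\eta^{-2n}\df(u),\qquad s\in S.$$
\end{enumerate}
In the first case $n$ can be any positive integer bounding the dimension of the complex.
\end{theorem}

\begin{proof}
In both cases $\Gamma$ is a cocompact lattice in a second countable locally compact group $G$ that has a cocompact lattice $\Lambda$ to which Proposition \ref{free} applies. In the first case take $G=\Gamma$, which is virtually torsion-free by Agol's theorem \cite{Agol}. In the second case take $G=SO(m,1)$ and a torsion-free standard cocompact arithmetic lattice. Such lattices act properly and cocompactly on CAT(0) cube complexes \cite{BW}. We induce $u$ from $\Gamma$ to $\Lambda$, correct it there, and induce back.

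Let $(\rho_0,H_0,\xi_0)$ be the representation of $\Lambda$ in (\ref{almostinvariant}). Choose a relatively compact Borel fundamental domain $\Omega$ for the right action of $\Lambda$ on $G$, and normalize Haar measure so that $\Omega$ has measure $1$. For $g\in\Gamma$ and $x\in\Omega$, define $l(g,x)\in\Lambda$ by the condition
$$g^{-1}\cdot x:=g^{-1}x\,l(g,x)\in\Omega.$$
This gives a measure-preserving action of $\Gamma$ on $\Omega$, and $l(gh,x)=l(g,x)l(h,g^{-1}\cdot x)$. For fixed $g$ the function $l(g,\cdot)$ takes finitely many values. On $H=L^2(\Omega;H_0)$ put
$$(\rho(g)f)(x)=\rho_0(l(g,x))f(g^{-1}\cdot x).$$
Let $\xi$ be the constant function $\xi_0$. By (\ref{almostinvariant}), $\langle\rho(s)\xi,\xi\rangle=1+O(\eta)$. Dividing $\eta$ by a constant at the end gives condition 1.

Let $\epsilon=\df(u)$. If $\epsilon$ exceeds a fixed small multiple of $\eta^{2n}$, then $\pi=1\otimes\rho$ satisfies condition 2 for large $C$. So assume that it does not, and take $V$ from Proposition \ref{uniform}.

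A relatively compact Borel fundamental domain for the left action of $\Gamma$ gives an equivariant Borel map $\gamma:G\to\Gamma$ that takes finitely many values on compact sets. Let $Y=\Gamma\backslash G$. For $l\in\Lambda$, the formula
$$U_l(\Gamma x)=V(\gamma(x)^{-1}\gamma(xl))$$
defines a simple function, and so a unitary in $L^\infty(Y)\otimes B$. Let $\tau_l$ be right translation by $l$ on $L^2(Y)$. The unitaries $u'(l)=U_l\tau_l\in B(L^2(Y))\otimes B$ satisfy $u'(l)u'(l')=u'(ll')+O(\epsilon)$.

Restrict $u'$ to the generators of $\Lambda$. It has defect $O(\epsilon)$, and the algebra $B_{u'}$ lies in $L^\infty(Y)\otimes B$. So Proposition \ref{free} gives a representation of $\Lambda$ of the form $l\mapsto c_l\tau_l$, with unitaries $c_l\in M(L^\infty(Y)\otimes B\otimes K(H_0))$. Viewed as functions on $Y$, they satisfy
$$c_{ll'}(y)=c_l(y)c_{l'}(yl)\quad\text{a.e.},\qquad c_l=U_l\otimes\rho_0(l)+O(\eta^{-n}\epsilon),$$
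the second for $l$ in any fixed finite set.

On $L^2(\Omega;\mathcal K\otimes H_0)$, where $B\subset B(\mathcal K)$, define
$$(\pi(g)f)(x)=V(\gamma(x))\,c_{l(g,x)}(\Gamma x)\,V(\gamma(g^{-1}\cdot x))^*f(g^{-1}\cdot x).$$
Since $l(g,\cdot)$ and $\gamma|_\Omega$ take finitely many values, $\pi(g)$ is a unitary in $M(B\otimes K(H))$. We have $x\,l(g,x)=g(g^{-1}\cdot x)$, so the two cocycle identities show that $\pi$ is a homomorphism. With $x'=g^{-1}\cdot x$, the same equality gives
$$V(\gamma(x))\,U_{l(g,x)}(\Gamma x)\,V(\gamma(x'))^*=V(\gamma(x))V(\gamma(x)^{-1}g\gamma(x'))V(\gamma(x'))^*=V(g)+O(\epsilon).$$
Therefore $\pi(s)=u(s)\otimes\rho(s)+O(\eta^{-n}\epsilon)$.
\end{proof}

\section{An application: Completely positive maps and traces}

\begin{corollary}\label{ucp}
Let $\Gamma$ and $n$ be as in Theorem \ref{main}. There is $C$ such that for every $u:S\to U(B)$ there is a unital completely positive (ucp) map $\psi:C^*(\Gamma)\to B$ with
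$$\|\psi(s)-u(s)\|\le C\df(u)^{1/(2n+1)},\qquad s\in S.$$
\end{corollary}

\begin{proof}
We may assume that $0<\epsilon=\df(u)<1$. Apply Theorem \ref{main} with $\eta=\epsilon^{1/(2n+1)}$, and let $\psi=(1\otimes\xi)^*\pi(\cdot)(1\otimes\xi)$. Then $\|\psi(s)-u(s)\|\le\eta+C\eta^{-2n}\epsilon=(1+C)\eta$.
\end{proof}

A {\it discrete asymptotic homomorphism} is a pointwise bounded sequence of maps $f_k:A\to B_k$ inducing a $\ast$-homomorphism $A\to\prod B_k/\bigoplus B_k$. We call it unital if this $\ast$-homomorphism is unital. Two such sequences are {\it equivalent} if they induce the same $\ast$-homomorphism.

A tracial state is {\it MF} if it is the pointwise limit of ${\rm tr}\circ f_k$ for a discrete asymptotic homomorphism into matrix algebras. It is {\it quasidiagonal} if the $f_k$ can also be chosen completely positive and contractive.

\begin{corollary}\label{traces}
Let $\Gamma$ be as in Theorem \ref{main}. Every unital discrete asymptotic homomorphism from $C^*(\Gamma)$ to unital C*-algebras is equivalent to a ucp one. Every MF-trace on $C^*(\Gamma)$ is quasidiagonal.
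\end{corollary}

\begin{proof}
For large $k$, let $u_k(s)$ be the unitary part of $f_k(s)$. Then $\df(u_k)\to0$. Corollary \ref{ucp} gives ucp maps $\psi_k$ with $\|\psi_k(s)-f_k(s)\|\to0$. The induced ucp map into $\prod B_k/\bigoplus B_k$ sends each $s\in S$ to a unitary, so $S$ lies in its multiplicative domain. It is thus a $\ast$-homomorphism, and it agrees on $S$ with the one induced by $(f_k)$. So the two sequences are equivalent.

If $(f_k)$ witnesses that a trace is MF, then $f_k(1)$ is asymptotically a projection whose normalized trace tends to $1$. Compress by this projection and apply the first statement.
\end{proof}

\begin{remark}
{\rm Theorem \ref{main} does not extend to all hyperbolic groups. Suppose that $\Gamma$ has property (T) and that $\omega$ is a real $2$-cocycle with non-zero class. The regular representations twisted by $e^{it\omega}$ have defect $O(t)$. The argument of \cite{ISW} shows that, as $t\to0$, they cannot be approximated by ucp maps from $C^*(\Gamma)$ into the twisted group algebras. So Corollary \ref{ucp} fails for such $\Gamma$. We do not know whether Theorem \ref{main} holds for every hyperbolic group with the Haagerup property.}
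\end{remark}

\end{document}
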